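\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\step}[2]{\smallskip\noindent\emph{Step #1. #2}\par}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}

\title[Boundary observability from measurable sets]{Boundary Observability from Measurable Sets for Parabolic Equations on $C^1$ Domains}
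\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Dirichlet solutions of parabolic equations on a bounded $C^1$ domain are observable through their conormal derivative on any subset of the lateral boundary of positive measure. The leading coefficients are Lipschitz in space and time, and the lower order coefficients are bounded. At a fixed observation density, the cost is $e^{C/T}$ in small time. The same argument gives a parabolic version of Tolsa's boundary unique continuation theorem for $C^1$ domains.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main results}

Fix a time $T>0$ and a bounded connected open set $\Omega\subset\R^n$, $n\ge2$, of class $C^1$, with outer unit normal $\nu$. This paper concerns real solutions of
\begin{equation}\label{eq}
 \begin{cases}
 \partial_tu-\dv(A\nabla u)+b\cdot\nabla u+au=0&\text{in }\Omega\times(0,T),\\
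 u=0&\text{on }\partial\Omega\times(0,T),\\
 u(0)=u_0\in L^2(\Omega).
 \end{cases}
\end{equation}
All coefficients depend on $(x,t)$. The matrix $A$ is symmetric and, for some $M\ge1$,
\begin{equation}\label{coef}
 M^{-1}\Id\le A\le M\Id,\qquad
 \operatorname{Lip}_{x,t}A+\norm b_\infty+\norm a_\infty\le M.
\end{equation}
The observed quantity is the conormal derivative $\partial_Au=A\nabla u\cdot\nu$. Subsets of $\partial\Omega\times(0,T)$ are measured by the product of surface measure and Lebesgue measure.

\begin{theorem}\label{thm-main}
Let $D\subset\partial\Omega\times(0,T)$ be measurable, with $|D|\ge\mu T>0$. Then all solutions of \eqref{eq}--\eqref{coef} satisfy
\begin{equation}\label{obs}
 \norm{u(T)}_{L^2(\Omega)}\le e^{C(T+1/T)}\int_D|\partial_Au|,
 \qquad C=C(\Omega,M,\mu).
\end{equation}
\end{theorem}

Observability from open parts of a sufficiently smooth boundary is classical \cite{FI,LR}. Measurable boundary sets were treated in \cite{AEWZ} for the free heat equation, when the boundary is real analytic near the observation set, and in \cite{EMZ1,EMZ2} for analytic coefficients. Without analyticity, elliptic propagation of smallness \cite{LM} gives interior observability for autonomous equations \cite{BM} and elliptic estimates from measurable boundary sets \cite{BZ}. Boundary spectral inequalities from measurable sets were recently obtained on $W^{2,\infty}$ manifolds \cite{CLL}. Such inequalities are tied to a fixed operator. For bounded time-dependent potentials, Wang and Zhang \cite{WZ} proved observability from measurable \emph{interior} sets of $C^2$ domains. To our knowledge, Theorem~\ref{thm-main} is new for a bounded time-dependent potential even when $\Omega$ is a ball and $A=\Id$. It also appears to be new for the free heat equation when the boundary is only $C^1$.

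The proof is local. Given an open set $\Oc\subset\R^n$, we call $u$ a \emph{local solution in $\Oc$} if it satisfies the first line of \eqref{eq} in $(\Omega\cap\Oc)\times(0,T)$ and $\chi u\in L^2(0,T;H^1_0(\Omega))$ for all $\chi\in C_c^\infty(\Oc)$.

\begin{theorem}[Boundary unique continuation]\label{thm-uc}
Assume \eqref{coef}, let $\Omega\cap\Oc$ be connected, and let $u$ be a local solution in $\Oc$. For almost every $t\in(0,T)$, either $u(t)\equiv0$ in $\Omega\cap\Oc$, or $\partial_Au(t)\ne0$ almost everywhere on $\partial\Omega\cap\Oc$.
\end{theorem}

For harmonic functions, this question goes back to Lin \cite{Lin}. It was answered for $C^{1,\mathrm{Dini}}$ domains in \cite{AE,KN} and for $C^1$ domains by Tolsa \cite{T}; see \cite{G} for variable coefficients. The parabolic results that we know, such as \cite{EF,EFV}, require a smoother or convex boundary. Corollary~\ref{cor-control} records the consequences of Theorem~\ref{thm-main} for null controllability and the bang--bang property.

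\subsection{Main difficulties and proof strategy}

We build on the central idea of \cite{WZ}. A Gaussian frequency is the mean of an oscillator energy. As the scale decreases, it falls at a rate given by the variance of that energy. If the frequency $N$ is large, a small energy variance forces the Gaussian-weighted solution to spread out in space. But the spatial covariance is a Hessian of the logarithm of the Gaussian mass with respect to the center, so its average over centers is bounded. Hence the frequency falls at most centers. In \cite{WZ} the rate is of order $\sqrt N$ per scale, and the argument takes place on a single time slice.

Two obstacles arise at the boundary. First, no estimate at a single time can hold. In a ball, a nonzero combination of two radial Dirichlet eigenfunctions has zero normal derivative on the whole sphere. Correspondingly, averaging over centers on the boundary controls only the tangential covariance. Second, on a Lipschitz graph of slope $\eps$ the frequency may grow by $\eps N$ per scale. For a $C^1$ boundary these errors need not be summable, and a decrease of order $\sqrt N$ cannot compensate for them.

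We remove both obstacles by averaging over the \emph{time} of the Gaussian vertex as well. On a fixed time slice, moving the vertex in time changes the width of the Gaussian. The second derivative in this new parameter is the variance of the squared distance to the center, which supplies the missing normal direction. The first derivative shows that, when the frequency is nearly constant, only half of the oscillator energy is potential energy. The solution is then concentrated far from the turning points. There a Morawetz multiplier \cite{Mo}, used in place of the Hermite estimates in \cite{WZ}, gives an energy variance of order $N$.

A decrease by a fixed factor on a fixed fraction of the boundary beats a sufficiently small growth elsewhere. This balance is the one used for harmonic functions in \cite{T} and \cite{LMNN}. It leads to a small boundary cell with bounded frequency in which $D$ keeps a positive density. Compactness gives an observation estimate in that cell, and a telescoping argument proves \eqref{obs}.

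\subsection{Notation and two standard facts}
We write $y=(y',y_n)$, $B_r=B_r(0)$, and $\norm\cdot_2$ for the norm of $L^2(\Omega)$. Repeated indices are summed.

Let $u$ be a local solution and $v=\chi u$. By Lions' maximal regularity theorem for symmetric forms that are Lipschitz in time (see \cite{ADLO}), $v\in C((0,T];H_0^1)$, and $\partial_tv$ and $\dv(A\nabla v)$ are square integrable away from $t=0$. Moreover, $\int A\nabla v\cdot\nabla v$ is absolutely continuous for $t>0$ and obeys the product rule. For solutions of \eqref{eq} and $0<t-s\le1$, the energy method gives
\begin{equation}\label{energy}
 \begin{gathered}
 \norm{u(t)}_2\le e^{C_1(t-s)}\norm{u(s)}_2,\\
 (t-s)\norm{u(t)}_{H^1}^2+\int_s^t\bigl(\norm{\nabla u}_2^2+(\tau-s)\norm{\dv(A\nabla u)}_2^2\bigr)\,d\tau\le C\norm{u(s)}_2^2.
 \end{gathered}
\end{equation}

If $v\in H^1_0(\Omega)$ and $\dv(A\nabla v)\in L^2(\Omega)$, then $\partial_Av\in L^2(\partial\Omega)$, and the Rellich identity
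\begin{equation}\label{rellich}
 \int_{\partial\Omega}\frac{X\cdot\nu}{A\nu\cdot\nu}|\partial_Av|^2
 =\int_\Omega2\dv(A\nabla v)X\cdot\nabla v+2\partial_iX_k(A\nabla v)_i\partial_kv-\dv(A_{ij}X)\partial_iv\partial_jv
\end{equation}
holds for every Lipschitz vector field $X$. This is valid on all Lipschitz domains; see \cite[Chapter 5]{N} and \cite{JK,MT}.

\section{Reduction to an observation estimate on one time interval}

\subsection{Observation on one interval}

Both main theorems follow from the next statement, whose proof is completed in Subsection~\ref{sub-proof}.

\begin{theorem}[Observation estimate on one interval]\label{thm-one}
Let $\Oc$ be open, let $\Kc\subset\overline\Omega\cap\Oc$ be compact and connected, and let $\mu>0$. Let $u$ be a local solution in $\Oc$, let $I\subset(0,T]$ be a compact interval, and let $\Lambda\ge1$. Suppose that
\begin{equation}\label{hyp}
 |I|\ge\Lambda^{-1},\qquad
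 \norm{u(t)}_{H^1(\Omega\cap\Oc)}\le1,\qquad
 \norm{u(t)}_{L^2(\Omega\cap\Kc)}^2\ge e^{-\Lambda}\quad(t\in I).
\end{equation}
If $D\subset(\Kc\cap\partial\Omega)\times I$ is measurable and $|D|\ge\mu|I|$, then
\[
 \int_D|\partial_Au|\ge e^{-C\Lambda},\qquad C=C(\Omega,\Oc,\Kc,M,\mu).
\]
\end{theorem}

\subsection{Telescoping and boundary observability}

The summation below follows \cite{Mi,PW}. The intervals are chosen so that the constant depends on $D$ only through $\mu$.

\begin{proof}[Proof of Theorem~\ref{thm-main} from Theorem~\ref{thm-one}]
If $T>1$, we divide $(0,T)$ into equal intervals of length in $[1/2,1]$, select one in which $D$ has at least its average density, and use \eqref{energy}. So we may assume $T\le1$, and also $u(T)\ne0$. Put $S=|\partial\Omega|$ and $m(t)=|\{x:(x,t)\in D\}|\le S$. The function $h(t)=e^{-C_1t}\norm{u(t)}_2$ is positive and nonincreasing.

\step1{We derive an interpolation inequality.}
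Call an interval $(s,t)$ \emph{good} if the mean of $m$ on it is at least $\mu/8$. For such an interval, let $\delta=t-s$, and let $O(s,t)$ be the integral of $|\partial_Au|$ over the part of $D$ with times in $(s,t)$. The interval $I=[s+\mu\delta/(16S),t]$ has length at least $\delta/2$, and $\int_Im\ge\mu\delta/16$. On $I$ we have $\norm u_{H^1}\le C\delta^{-1/2}h(s)$ and $\norm u_2\ge h(t)$. We divide $u$ by $C\delta^{-1/2}h(s)$ and apply Theorem~\ref{thm-one} with
\[
 \Oc=\R^n,\qquad\Kc=\overline\Omega,\qquad\Lambda=C/\delta+2\log(h(s)/h(t)).
\]
This gives $O(s,t)\ge e^{-C\Lambda}h(s)$. Hence, for some $\theta=\theta(\Omega,M,\mu)\in(0,1)$,
\[
 h(t)\le e^{C/\delta}O(s,t)^\theta h(s)^{1-\theta}.
\]
By Young's inequality,
\begin{equation}\label{tele}
 e^{-\alpha}h(t)\le O(s,t)+e^{-(1+\theta)\alpha}h(s)
 \qquad\text{whenever }\alpha\ge C/(\theta^2\delta).
\end{equation}

\step2{We find a sequence of good intervals.}
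Let $t_*$ minimize $\int_0^t(m-\mu/2)$ over $t\in[0,T]$. Then $T-t_*\ge\mu T/(2S)$, and $\int_{t_*}^{t_*+r}m\ge\mu r/2$ for $r\le T-t_*$. Put $\gamma=\mu/(4S)$ and $r_j=\gamma^j(T-t_*)$. The integral of $m$ over $(t_*+r_{j+1},t_*+r_j)$ is at least $\mu r_j/4$. If this interval is divided into $p$ equal parts, at least $p\mu/(8S)$ of them are therefore good.

Choose an integer $k_0$ with $(1+\theta)^{k_0}\ge1/\gamma$, and then $p\ge8Sk_0/\mu$. Keep $k_0$ good parts for each $j\ge0$, and list all of them from right to left as $(s_k,t_k)$, $k\ge0$. Then
\[
 t_{k+1}\le s_k,\qquad t_k-s_k\ge c(1+\theta)^{-k}T.
\]

\step3{We sum the estimates.}
For large $C_2$, we may use $\alpha_k=C_2(1+\theta)^k/T$ in \eqref{tele}. Since $h(s_k)\le h(t_{k+1})$,
\[
 e^{-\alpha_k}h(t_k)-e^{-\alpha_{k+1}}h(t_{k+1})\le O(s_k,t_k).
\]
The function $h$ is bounded and $\alpha_k\to\infty$. Summation gives $e^{-C_2/T}h(t_0)\le\int_D|\partial_Au|$, and $h(T)\le h(t_0)$ yields \eqref{obs}.
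\end{proof}

\section{Gaussian frequency and local mass bounds}\label{sec-freq}

Throughout Sections~\ref{sec-freq} and \ref{sec-red}, $u$ satisfies \eqref{hyp}.

\subsection{Charts and Gaussian frequency}\label{sub-chart}

Let $\eps>0$ be smaller than a dimensional constant. For $x_0\in\Kc$ and $t_0\in I$, the \emph{chart at $(x_0,t_0)$} is the change of variables
\[
 (x,t)\longmapsto\bigl(\ell^{-1}\mathsf RA(x_0,t_0)^{-1/2}(x-x_0),\ \ell^{-2}(t-t_0)\bigr),
\]
where $\mathsf R$ is a suitable rotation. We also multiply $u$ by $c\ell^{n/2}$, and we keep the names of all transformed objects. Since $\partial\Omega$ is $C^1$, there is $\ell=\ell(\eps,\Omega,\Oc,\Kc,M)>0$, the same for all charts, such that in $B_4$ and for $t\in I\cap[-1,1]$,
\begin{equation}\label{chart}
 \begin{gathered}
 \Omega=\{y_n>\varphi(y')\},\qquad|\nabla\varphi|\le\eps,\qquad
 |A-\Id|+|\nabla A|+|\partial_tA|\le\eps,\\
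 |\partial_tu-\dv(A\nabla u)|\le\eps(|\nabla u|+|u|),\qquad
 \norm{u(t)}_{H^1(\Omega\cap B_4)}\le1.
 \end{gathered}
\end{equation}
If the chart does not meet the boundary, we take $\varphi\equiv-5$. In this subsection all constants depend only on $n$.

Let $f=\chi u$, extended by zero, where $\chi\in C_c^\infty(B_4)$ equals one on $B_3$ and $0\le\chi\le1$. We use the frequency of Poon \cite{Po} in the commutator form of \cite{Ph}. To obtain a boundary term of the right sign, in the spirit of \cite{AE,KN}, we replace $|y|^2$ by
\[
 q(y)=|y|^2-20\eps|y|y_n.
\]
This function is homogeneous of degree two and of class $C^{1,1}$, with $\nabla^2q=2\Id+O(\eps)$ and $|y|^2/2\le q\le2|y|^2$.

A \emph{vertex} is a point $z=(x,t)$ with $x\in\overline\Omega\cap B_2$. For $0<\sigma\le\eps$ with $t-\sigma\in I\cap[-1,1]$, define
\[
 w(y)=f(y,t-\sigma)e^{-q(y-x)/(8\sigma)},\qquad
 \Lc=-\sigma\dv(A\nabla\,\cdot\,)+U,\qquad
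 U=\frac{q}{8\sigma}-\frac{A\nabla q\cdot\nabla q}{64\sigma}.
\]
Here $A$ is evaluated at $(y,t-\sigma)$, and $q$ at $y-x$. The mass, frequency and energy variance are
\[
 H(z,\sigma)=\norm w_2^2,\qquad
 N(z,\sigma)=\frac{\langle\Lc w,w\rangle}{H},\qquad
 V(z,\sigma)=\frac{\norm{(\Lc-N)w}_2^2}{H}.
\]
The functions $H$ and $N$ are continuous where $H>0$, and $V$ is defined for almost every value of $t-\sigma$. We denote by $\E$ and $\Var$ the mean and variance of functions of $Y=(y-x)/\sqrt\sigma$ under the probability measure $w^2\,dy/H$. In $B_4$,
\begin{equation}\label{U}
 U=(1+O(\eps))|Y|^2/16,\qquad|\nabla_YU|\le C|Y|.
\end{equation}
Consequently $\E|Y|^2\le CN$, and $N\ge c>0$ by the uncertainty principle.

\begin{lemma}\label{lem-freq}
Wherever
\begin{equation}\label{floor}
 H(z,\sigma)\ge e^{-1/(8\sigma)},
\end{equation}
the following inequalities hold for almost every value of $t-\sigma$:
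\begin{gather}
 |\sigma\partial_\sigma\log H-2N|\le C\eps N,\qquad
 \sigma\partial_\sigma N\ge V-C\eps N,\label{mono}\\
 |\nabla_x\log H|\le C\sqrt{N/\sigma},\qquad
 |\partial_t\log H|\le CN/\sigma.\label{lip}
\end{gather}
\end{lemma}
\begin{proof}
\step1{We conjugate the equation.}
Put $X=\frac14A\nabla q(y-x)$ and $g=\partial_tf-\dv(A\nabla f)$. Direct differentiation gives
\[
 \sigma\partial_\sigma w=\Lc w-X\cdot\nabla w-\tfrac n4w+F,\qquad
 F=\bigl(\tfrac n4-\tfrac12\dv X\bigr)w-\sigma e^{-q/(8\sigma)}g.
\]
By \eqref{chart},
\begin{equation}\label{X}
 \nabla X=\tfrac12\Id+O(\eps),\qquad X\cdot\nabla U=(1+O(\eps))U,\qquad
 \sigma\partial_\sigma U=-(1+O(\eps))U.
\end{equation}
Write $\Ec=\langle\Lc w,w\rangle=\Ec_1+\Ec_2$, where $\Ec_1=\sigma\int A\nabla w\cdot\nabla w$ and $\Ec_2=\int Uw^2$. Then $\sigma\int|\nabla f|^2e^{-q/(4\sigma)}\le C\Ec$. We also have
\[
 |g|\le\eps(|\nabla f|+|f|)+C(|\nabla u|+|u|)\mathbf1_{B_4\setminus B_3},
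\]
and $q(y-x)\ge1/2$ outside $B_3$. Using \eqref{floor}, $\sigma\le\eps$ and $N\ge c$, we obtain
\begin{equation}\label{F}
 \norm F_2^2\le C\eps^2(H+\Ec)+C\sigma^2e^{-1/(8\sigma)}\le C\eps^2NH.
\end{equation}

\step2{We check the sign of the boundary term.}
Let $y\in\partial\Omega\cap B_4$, $v=y-x$ and $\tilde\nu=(\nabla\varphi(y'),-1)$. Since $x_n\ge\varphi(x')$, we have $v\cdot\tilde\nu\ge-2\eps|v|$. Also $-v_n(v\cdot\tilde\nu)\ge-\eps|v|^2$. Hence
\[
 \nabla q(v)\cdot\tilde\nu=2v\cdot\tilde\nu+20\eps\Bigl(|v|-\frac{v_n(v\cdot\tilde\nu)}{|v|}\Bigr)\ge10\eps|v|.
\]
As $|(A-\Id)\nabla q\cdot\tilde\nu|\le6\eps|v|$, it follows that $X\cdot\nu\ge0$. We apply \eqref{rellich} to the second order part of $\Lc$ and integrate the potential part by parts. With \eqref{X}, this gives
\[
 2\bigl\langle\Lc w,X\cdot\nabla w+\tfrac n4w\bigr\rangle\le\Ec_1-\Ec_2+C\eps\Ec.
\]

\step3{We differentiate the mass and the energy.}
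The product rule gives $\sigma\partial_\sigma\Ec=2\langle\Lc w,\sigma\partial_\sigma w\rangle+\Ec_1-\Ec_2+O(\eps\Ec)$. Therefore
\[
 \sigma\partial_\sigma\Ec\ge2\langle\Lc w,\Lc w+F\rangle-C\eps\Ec,\qquad
 \sigma\partial_\sigma H=2\Ec+2\langle F,w\rangle+O(\eps H).
\]
The second relation and \eqref{F} prove the first part of \eqref{mono}. The two relations together give
\[
 \sigma\partial_\sigma N\ge2V+\frac{2\langle(\Lc-N)w,F\rangle}{H}-C\eps N
 \ge V-\frac{\norm F_2^2}{H}-C\eps N,
\]
which proves the second part. Finally, differentiation of the weight on a fixed time slice gives
\[
 \nabla_x\log H=\frac{\E\,\nabla q(Y)}{4\sqrt\sigma},\qquad
 (\partial_t+\partial_\sigma)\log H=\frac{\E\,q(Y)}{4\sigma}.
\]
These formulas, $\E|Y|^2\le CN$ and \eqref{mono} imply \eqref{lip}.
\end{proof}

In particular, if \eqref{floor} holds for all $\sigma\in[\sigma_1,\sigma_2]$, then
\begin{equation}\label{almost}
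 N(z,\sigma_1)\le(\sigma_2/\sigma_1)^{C\eps}N(z,\sigma_2).
\end{equation}

\begin{lemma}\label{lem-floor}
Let $\kappa=1/130$. Suppose that $H(z,2\sigma_1)$ is defined and $H(z,\sigma_1)\ge e^{-\kappa/\sigma_1}$. Then $N(z,\sigma_1)\le1/\sigma_1$. Moreover,
\begin{equation}\label{lower}
 H(z,\sigma)\ge\exp\Bigl(-\frac1{10\sqrt{\sigma\sigma_1}}\Bigr)
\end{equation}
for every $\sigma\le\sigma_1$ at which $H$ is defined. In particular, \eqref{floor} holds at these scales.
\end{lemma}
\begin{proof}
As long as \eqref{floor} holds, $\sqrt\sigma N$ is nondecreasing and $N\le\sigma\partial_\sigma\log H\le3N$. Since $\kappa<1/16$ and $H$ increases, \eqref{floor} persists on $[\sigma_1,2\sigma_1]$. Using $H\le1$, we get
\[
 \frac\kappa{\sigma_1}\ge\int_{\sigma_1}^{2\sigma_1}N\,\frac{d\sigma}\sigma\ge\frac12N(z,\sigma_1).
\]
For $\sigma<\sigma_1$, as long as \eqref{floor} holds,
\[
 -\log H(z,\sigma)\le\frac\kappa{\sigma_1}+\frac{6\kappa}{\sigma_1}\int_\sigma^{\sigma_1}\sqrt{\frac{\sigma_1}\tau}\,\frac{d\tau}\tau
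 \le\frac{13\kappa}{\sqrt{\sigma\sigma_1}}<\frac1{8\sigma}.
\]
By continuity, \eqref{floor} never fails, and \eqref{lower} follows.
\end{proof}

\subsection{Local mass bounds}

We return to the original coordinates and put $\rho=\ell/(40\sqrt M)$. A chart at $(x,t)$ maps $B_\rho(x)$ into $B_{1/40}$, and the image of $B_{\rho/2}(x)$ contains $B_r$ with $r=1/(80M)$. The next lemma is a version of the interpolation inequalities of \cite{PW,PWZ} for our setting.

\begin{lemma}\label{lem-mass}
For every $\alpha>0$ there is $C=C(\alpha,\eps,\Omega,\Oc,\Kc,M)$ such that
\[
 \int_{\Omega\cap B_\rho(x)}u(t)^2\ge e^{-C\Lambda}
 \qquad\text{for }x\in\Kc,\ t\in I,\ t\ge\min I+\alpha/\Lambda.
\]
\end{lemma}
\begin{proof}
\step1{We pass to a smaller ball at a later time.}
Suppose that $\int_{\Omega\cap B_\rho(x)}u(s)^2\ge e^{-\Lambda'}$, where $\Lambda'$ is large. Put
\[
 \sigma_1=\kappa/(4\Lambda'),\qquad\vartheta=r^4/4,\qquad s'=s+\ell^2(1-\vartheta)\sigma_1,
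\]
and assume $[s-\ell^2\sigma_1,s']\subset I$. In the chart at $(x,s)$, the vertex $z=(0,\sigma_1)$ satisfies
\[
 H(z,\sigma_1)\ge ce^{-\Lambda'}e^{-1/(3200\sigma_1)}\ge e^{-\kappa/\sigma_1}.
\]
By \eqref{lower}, $H(z,\vartheta\sigma_1)\ge\exp(-1/(5r^2\sigma_1))$. The complement of $B_r$ contributes at most $\exp(-1/(2r^2\sigma_1))$ to this mass. Hence
\[
 \int_{\Omega\cap B_{\rho/2}(x)}u(s')^2\ge e^{-C_3\Lambda'}.
\]
Neither $C_3\ge1$ nor $s'-s$ depends on $x$.

\step2{We iterate along a chain.}
Since $\Kc$ is compact and connected, there is an integer $p$ such that any two of its points are joined by a chain of exactly $p$ points of $\Kc$, repetitions allowed, with consecutive distances at most $\rho/2$. We use Step~1 with $\Lambda'=C_3^jC'\Lambda$ for $j=0,\dots,p-1$. The total elapsed time does not depend on the chain and is at most $p\ell^2/(C'\Lambda)$. Choose the starting time so that the last step ends at $t$. For large $C'$, all the times used lie in $I$. At the starting time, \eqref{hyp} and a finite covering give a ball $B_\rho(x_1)$, with $x_1\in\Kc$, that carries mass at least $e^{-C'\Lambda}$. Following a chain from $x_1$ to $x$ proves the lemma.
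\end{proof}

\section{Frequency reduction and observation on one interval}\label{sec-red}

Until Subsection~\ref{sub-proof} we work in one chart with $\varphi(0)=0$. Constants depend only on $n$ unless stated otherwise. Put $R_0=1/(200n)$.

A \emph{cell} is a set $P=Q\times J$, where $Q\subset[-R_0/2,R_0/2]^{n-1}$ is a closed cube of side $R$ and $J$ is a closed time interval of length $\sigma\le\eps$. Its set of vertices is
\[
 \widehat P=\{(x,t):x'\in Q,\ 0\le x_n-\varphi(x')\le R,\ t\in J\}.
\]
We say that $P$ has \emph{label} $\lambda$ if
\begin{equation}\label{label}
 \frac1{16}\le\frac{R^2}{R_0^2\lambda\sigma}\le16,\qquad
 N(z,\sigma)\le\lambda\quad(z\in\widehat P),
\end{equation}
and if, for all $z\in\widehat P$ and $0<\tau\le\sigma$, the mass $H(z,\tau)$ is defined and satisfies \eqref{floor}.

\subsection{Energy variance and spatial covariance}

We first show that an approximate eigenfunction cannot concentrate on a ball of bounded radius where its kinetic energy is large.

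\begin{lemma}\label{lem-mor}
Let $L\ge1$, $\lambda\ge16L^2$, and let $W\in H^1(B_{\sqrt\lambda})$ solve $-\dv(A\nabla W)+U_0W=Z$. Assume that $A$ is symmetric and that, in $B_{\sqrt\lambda}$,
\[
 \tfrac12\Id\le A\le2\Id,\quad|\nabla A|\le\lambda^{-1/2},\quad|\nabla U_0|\le C_0\sqrt\lambda,\quad
 \norm W_{L^2}\le1,\quad\norm{\nabla W}_{L^2}^2\le C_0\lambda.
\]
If $U_0\le-\lambda/3$ in $B_{2L}$, then
\[
 \int_{B_L}W^2\le C(n,C_0,L)\,\frac{1+\norm Z_{L^2}}{\sqrt\lambda}.
\]
\end{lemma}
\begin{proof}
Let $\Theta=\sqrt{1+|Y|^2}$ and $A_0=A(0)$. Let $\zeta\ge0$ be a standard cutoff for $B_{\sqrt\lambda}$ that equals one on $B_{\sqrt\lambda/2}$. The field $X=\zeta A_0\nabla\Theta$ and its first two derivatives are bounded. By \eqref{rellich}, now without a boundary term,
\begin{align*}
 2\int\partial_iX_k(A\nabla W)_i\partial_kW
 ={}&\int\dv X\,\bigl(A\nabla W\cdot\nabla W+U_0W^2\bigr)\\
 &+\int(X\cdot\nabla U_0)W^2+2ZX\cdot\nabla W+(X\cdot\nabla A_{ij})\partial_iW\partial_jW.
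\end{align*}
The last integral is $O(\sqrt\lambda(1+\norm Z_{L^2}))$. So is the first integral on the right, as we see by testing the equation with $(\dv X)W$. Since $|\nabla\zeta|+|\nabla^2\Theta|\,|A-A_0|\le C\lambda^{-1/2}$, the left side equals
\[
 2\int\zeta\,\nabla^2\Theta(A_0\nabla W,A_0\nabla W)+O(\sqrt\lambda).
\]
The function $\Theta$ is convex, and uniformly convex on $B_{2L}$. Thus
\[
 \int_{B_{2L}}|\nabla W|^2\le C\sqrt\lambda\,(1+\norm Z_{L^2}).
\]
Now test the equation with $\zeta_1^2W$, where $\zeta_1$ is a cutoff for $B_{2L}$ equal to one on $B_L$. The sign of $U_0$ gives $\lambda\int_{B_L}W^2\le C\sqrt\lambda(1+\norm Z_{L^2})$.
\end{proof}

The next lemma is the main step of the paper.

\begin{lemma}\label{lem-drop}
There is $\eta=\eta(n)\in(0,1/10)$ with the following property. If $\eps\le\eta^2$ and $P$ has label $\lambda\ge1/\eta$, then some $z=(x,t)\in\widehat P$ satisfies
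\[
 x_n-\varphi(x')\le2\eps R,\qquad N(z,\eta\sigma)\le(1-\eta)\lambda.
\]
\end{lemma}
\begin{proof}
Suppose that there are counterexamples for a sequence $\eta\to0$. All limits below are taken along this sequence, so that $\eps\to0$ and $\lambda\to\infty$.

\step1{We determine the mass up to a factor $e^{o(\lambda)}$.}
Let $z\in\widehat P$ satisfy $x_n-\varphi(x')\le2\eps R$. Then $N(z,\eta\sigma)>(1-\eta)\lambda$ and $N(z,\sigma)\le\lambda$. Since $\eps\log(1/\eta)\le\eta$, \eqref{mono} and \eqref{almost} give, for $\eta\sigma\le\tau\le\sigma$,
\begin{equation}\label{pinch}
 \begin{gathered}
 N(z,\tau)=(1+O(\eta))\lambda,\qquad
 \int_{\eta\sigma}^\sigma V(z,\tau)\,\frac{d\tau}\tau\le C\eta\lambda,\\
 \log H(z,\tau)=\log H(z,\sigma)+2\lambda\log(\tau/\sigma)+o(\lambda).
 \end{gathered}
\end{equation}
Let $(x_0',t_0)$ be the center of $P$, and put $\tau_0=2\eta\sigma$. For $\xi\in[-2,2]^{n-1}$, $\beta\in[1/4,2]$ and $s\in[t_0-\tau_0,t_0]$, define
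\[
 x(\xi)=\bigl(x_0'+\sqrt{\lambda\tau_0}\,\xi,\ \varphi(x_0')+\eps R\bigr),\qquad
 \tau=\tau_0/\beta,\qquad z=(x(\xi),s+\tau).
\]
As $\sqrt{\lambda\tau_0}\le C\sqrt\eta R$, all these vertices lie in $\widehat P$ and satisfy \eqref{pinch}. By \eqref{lip} at scale $\sigma$, the oscillation of $\log H(\cdot,\sigma)$ over them is at most $C\sqrt\eta\lambda$. Hence there is a number $c_*$, independent of $(\xi,\beta,s)$, such that
\begin{equation}\label{G}
 G_s(\xi,\beta):=\frac1\lambda\log\int f(y,s)^2e^{-\beta q(y-x(\xi))/(4\tau_0)}\,dy-c_*=-2\log\beta+o(1)
\end{equation}
uniformly. Indeed, the integral is $H(z,\tau)$.

\step2{We average over the center and the width.}
Write $q=q(Y)$ and $q_i=\partial_iq(Y)$ for $i<n$, where $Y=(y-x(\xi))/\sqrt\tau$. Differentiation under the integral gives
\begin{align*}
 \partial_\beta G_s&=-\frac{\E q}{4\beta\lambda},&
 \partial_\beta^2G_s&=\frac{\Var q}{16\beta^2\lambda},\\
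 \partial_{\xi_i}G_s&=\frac{\sqrt\beta\,\E q_i}{4\sqrt\lambda},&
 \partial_{\xi_i}^2G_s&=\frac\beta{16}\Var q_i-\frac\beta4\E\,\partial_i^2q.
\end{align*}
All these second derivatives are bounded below by $-C$. Comparing first derivatives with difference quotients, we may therefore differentiate \eqref{G} once on the smaller set $\Pi=[-1,1]^{n-1}\times[1/2,1]$. The result is
\begin{equation}\label{means}
 \E q=(8+o(1))\lambda,\qquad\E q_i=o(\sqrt\lambda).
\end{equation}
Integrating the second derivatives over $\Pi$ shows that, for each $s$, the average of $\lambda^{-1}\Var q+\sum_{i<n}\Var q_i$ over $\Pi$ is at most $C$. The change of variables $(s,\beta)\mapsto(s+\tau,\tau)$ and \eqref{pinch} show that the average of $V$ over $(\xi,\beta)\in\Pi$ and $s$ is at most $C\eta\lambda$. We can thus fix $(\xi,\beta,s)$ for which \eqref{means} holds and
\begin{equation}\label{vars}
 \Var q\le C\lambda,\qquad\Var q_i\le C\quad(i<n),\qquad V\le C\eta\lambda.
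\end{equation}

\step3{We locate half of the mass in a ball of bounded radius.}
By Chebyshev's inequality, with probability at least $1/2$ the point $Y$ lies in the rescaled domain and satisfies
\[
 |q-\E q|\le C\sqrt\lambda,\qquad|q_i-\E q_i|\le C\quad(i<n).
\]
Let $\mathcal G$ be the set of such points. The rescaled boundary is a graph on which
\[
 |Y_n|\le2\eps R/\sqrt\tau+\eps|Y'|=o(\sqrt\lambda)+\eps|Y'|.
\]
For $Y\in\mathcal G$, \eqref{means} gives $|Y|^2=(8+o(1))\lambda$ and $|Y'|=o(\sqrt\lambda)$. Since $Y$ lies above the graph,
\[
 Y=\sqrt{8\lambda}\,e_n+o(\sqrt\lambda).
\]
On a segment joining two points $Y,\widetilde Y$ of $\mathcal G$, we therefore have
\[
 \nabla q=2\sqrt{8\lambda}\,e_n+o(\sqrt\lambda),\qquad\nabla q_i=2e_i+o(1).
\]
The inequalities defining $\mathcal G$ now give $|Y-\widetilde Y|\le C+o(1)|Y-\widetilde Y|$. Thus $\mathcal G\subset B_L(Y_*)$ for some $Y_*\in\mathcal G$ and $L=L(n)$.

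\step4{We apply the non-concentration estimate.}
Let $W$ be $w$ written in the variable $Y$ and normalized in $L^2$. It solves
\[
 -\dv_Y(A\nabla_YW)+(U-N)W=Z,\qquad\norm Z_{L^2}^2=V,\qquad\norm{\nabla W}_{L^2}^2\le C\lambda.
\]
The ball $B_{\sqrt\lambda}(Y_*)$ lies in the rescaled domain, and $|\nabla_YA|\le\eps\sqrt\tau\le\lambda^{-1/2}$. By \eqref{U}, $|\nabla_YU|\le C\sqrt\lambda$ in this ball, and $U=(1/2+o(1))\lambda$ in $B_{2L}(Y_*)$. Since $N=(1+o(1))\lambda$, Lemma~\ref{lem-mor} applies with $U_0=U-N$. With \eqref{vars}, it gives
\[
 \frac12\le\int_{B_L(Y_*)}W^2\le C(\lambda^{-1/2}+\sqrt\eta)\longrightarrow0,
\]
a contradiction.
\end{proof}

\subsection{Collective frequency reduction and covering}

From now on $\eta$ is fixed, and $\lambda_*=1/\eta$.

\begin{proposition}\label{prop-divide}
There are $\eps_0>0$, $K\ge2$ and $\gamma\in(0,1)$, depending only on $n$, such that the following holds when $\eps\le\eps_0$. Every cell $P$ with label $\lambda>\lambda_*$ can be divided into congruent cells $P'$ of duration $\sigma/K^2$, with labels $\lambda(P')\in[\lambda/2,2\lambda]$ satisfying
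\begin{equation}\label{contract}
 \sum_{P'}\lambda(P')|P'|\le\gamma\lambda|P|.
\end{equation}
Moreover, $N(z,\tau)\le2\lambda$ for $z\in\widehat P$ and $\sigma/K^2\le\tau\le\sigma$.
\end{proposition}
\begin{proof}
We choose a large even $K$ with $K^{-2}\le\eta/e$ first, and $\eps_0\le\eta^2$ afterwards. Divide $J$ into $K^2$ parts. Divide each side of $Q$ into $K/2$, $K$ or $2K$ parts, so that the new side $R'$ and the new duration $\sigma'=\sigma/K^2$ satisfy
\[
 1/4\le R'^2/(R_0^2\lambda\sigma')\le4.
\]
The first condition in \eqref{label} then holds for every new label in $[\lambda/2,2\lambda]$. By \eqref{almost}, the last assertion holds for small $\eps_0$, and every $P'$ can be given the label $K^{C\eps}\lambda$.

Let $z=(x,t)$ be the vertex from Lemma~\ref{lem-drop}, and choose $P'$ containing $(x',t)$. Consider
\[
 \mathcal N=\log H(\cdot,\eta\sigma)-\log H(\cdot,\eta\sigma/e).
\]
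By \eqref{mono} and \eqref{almost}, on $\widehat P$ we have
\[
 (2-C\eps)N(\cdot,\eta\sigma/e)\le\mathcal N\le(2+C\eps)N(\cdot,\eta\sigma).
\]
By \eqref{lip} and \eqref{label}, $|\nabla_x\mathcal N|\le C\lambda/R$ and $|\partial_t\mathcal N|\le C\lambda/\sigma$ there, with $C$ independent of $K$. Each $\tilde z\in\widehat{P'}$ is joined to $z$ within $\widehat P$ by a path of spatial length at most $C(\eps+K^{-1})R$ and duration at most $\sigma/K^2$. Therefore
\[
 N(\tilde z,\sigma')\le K^{C\eps}\bigl(1-\eta+C\eps+CK^{-1}\bigr)\lambda\le(1-\eta/2)\lambda,
\]
if $K$ is large and $\eps_0$ is small. We give this cell the label $(1-\eta/2)\lambda$.

There are at most $p=K^2(2K)^{n-1}$ cells, so their mean label is at most $(K^{C\eps}-\eta/(2p))\lambda$. Decreasing $\eps_0$ proves \eqref{contract} with $\gamma=1-\eta/(4p)$.
\end{proof}

\begin{proposition}\label{prop-cover}
Let $\eps\le\eps_0$, and let $P_0$ have duration $\sigma_0$ and label $\lambda_0>\lambda_*$. Let $E\subset P_0$ be measurable, with $|E|\ge\mu|P_0|>0$. Then there is a cell $P\subset P_0$, with label in $[\lambda_*/2,\lambda_*]$ and duration $\sigma$, such that $|E\cap P|\ge\mu|P|/2$ and
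\begin{equation}\label{cost}
 \log\frac{\sigma_0}\sigma+\log\frac{H(z,\sigma_0)}{H(z,\sigma)}\le\frac{C\lambda_0}\mu
 \qquad(z\in\widehat P).
\end{equation}
\end{proposition}
\begin{proof}
Starting from $P_0$, we apply Proposition~\ref{prop-divide} to every cell whose label exceeds $\lambda_*$. The remaining cells are called final. For a point of $P_0$, let $\Sigma$ be the sum of the labels of all cells, of all generations, that contain it. By \eqref{contract},
\[
 \int_{P_0}\Sigma\le\frac{\lambda_0|P_0|}{1-\gamma}.
\]
All labels are at least $\lambda_*/2\ge1$. So almost every point lies in a final cell, and $\Sigma$ is almost everywhere constant on each final cell. Those with $\Sigma>2\lambda_0/((1-\gamma)\mu)$ have total measure at most $\mu|P_0|/2$. Hence one of the other final cells, $P$, satisfies $|E\cap P|\ge\mu|P|/2$.

A vertex $z\in\widehat P$ is also a vertex of every ancestor of $P$. By \eqref{mono}, passing from an ancestor with label $\lambda'$ to its child lowers $\log H(z,\cdot)$ by at most $12\lambda'\log K$. It lowers the logarithm of the duration by $2\log K\le2\lambda'\log K$. Summing over the ancestors gives \eqref{cost}.
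\end{proof}

\subsection{From bounded frequency to boundary observation}

We regard $\partial_Au$ as a function of $(y',t)$ by means of the graph of $\varphi$.

\begin{proposition}\label{prop-base}
For each $\mu>0$ there are $\eps_1,c_1>0$, depending only on $n$ and $\mu$, with the following property. Let $\eps\le\eps_1$, and let $P=Q\times J$ have label in $[\lambda_*/2,\lambda_*]$. Let $z=(x,t)$, where $x$ is the boundary point above the center of $Q$ and $t=\max J$. Then every measurable $E\subset P$ with $|E|\ge\mu|P|$ satisfies
\[
 \int_E|\partial_Au|\ge c_1\sigma^{n/4}H(z,\sigma)^{1/2}.
\]
\end{proposition}
\begin{proof}
Otherwise there are counterexamples with $\eps=\eps_k\to0$ and $c_1=1/k$. In the $k$th of them, put
\[
 v_k(Y,s)=\sigma^{n/4}H(z,\sigma)^{-1/2}f(x+\sqrt\sigma Y,t+\sigma s),\qquad-1<s<0.
\]
The rescaled domain is $\{Y_n>\varphi_k(Y')\}$, with $\varphi_k(0)=0$ and $|\nabla\varphi_k|\le\eps_k$. Let $A_k$ be the rescaled matrix, and let $g_k(Y',s)$ be the conormal derivative of $v_k$. The rescaled sets $E_k$ lie in a fixed bounded subset of $\R^{n-1}\times[-1,0]$ and satisfy
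\begin{equation}\label{contra}
 |E_k|\ge c\mu,\qquad\int_{E_k}|g_k|\longrightarrow0.
\end{equation}
After discarding a small part of $E_k$, we may assume that all $E_k$ lie in one compact subset of $\R^{n-1}\times(-1,0)$.

\step1{We pass to a caloric limit.}
By \eqref{mono} and \eqref{almost}, locally uniformly in $s\in(-1,0)$,
\begin{equation}\label{tight}
 c(s)\le\int v_k^2e^{-q/(4|s|)}\,dY\le1,\qquad
 \int\bigl(|\nabla v_k|^2+|Y|^2v_k^2\bigr)e^{-q/(4|s|)}\,dY\le C(s).
\end{equation}
Since $\sigma\le\eps_k$, the cutoff $\chi$ equals one on any given bounded set of $Y$ when $k$ is large. Energy estimates for cutoffs of $v_k$ bound $\partial_sv_k$ and $\dv(A_k\nabla v_k)$ locally in $L^2$, up to the lateral boundary. We extend these functions by zero outside the domain.

Along a subsequence, $v_k\to v$ in $C_{\rm loc}((-1,0);L^2_{\rm loc})$ and weakly in $H^1_{\rm loc}$. The limit vanishes for $Y_n<0$ and is caloric for $Y_n>0$. Also $\dv(A_k\nabla v_k)$ converges weakly in $L^2_{\rm loc}$ to $\mathbf1_{\{Y_n>0\}}\Delta v$. For a test function $\zeta$, we can thus pass to the limit in
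\[
 \iint\zeta^2A_k\nabla v_k\cdot\nabla v_k
 =-\iint\zeta^2v_k\dv(A_k\nabla v_k)+2\zeta v_kA_k\nabla v_k\cdot\nabla\zeta.
\]
This shows that $\nabla v_k\to\nabla v$ strongly in $L^2_{\rm loc}$. The moment bound in \eqref{tight} prevents loss of mass at infinity, so $v\not\equiv0$.

\step2{We prove convergence of the conormal derivatives.}
We use \eqref{rellich} with $X=-\zeta(Y',s)^2\zeta_1(Y_n)e_n$, where $\zeta$ and $\zeta_1$ are test functions and $\zeta_1=1$ near zero, and integrate in $s$. The left side is $(1+o(1))\iint\zeta^2g_k^2$. By Step~1, the right side tends to the corresponding expression for $v$. Hence $\iint\zeta^2g_k^2\to\iint\zeta^2g^2$, where $g(Y',s)=-\partial_nv(Y',0^+,s)$. Green's formula shows that $g_k\to g$ weakly. Thus $g_k\to g$ strongly in $L^2_{\rm loc}$.

\step3{We use the analyticity of the limit.}
The odd extension of $v$ is caloric in $\R^n\times(-1,0)$. By \eqref{tight} and interior estimates, it is bounded by $Ce^{C|Y|^2}$ on compact time intervals. By Tychonoff's uniqueness theorem, it is given on short time intervals by convolution with the heat kernel. It is therefore real analytic in $(Y,s)$.

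If $g\equiv0$, the equation would force all normal derivatives of $v$ to vanish on $\{Y_n=0\}$, and hence $v\equiv0$. So $g$ is a nonzero analytic function, and its zero set has measure zero. It follows that $\int_{E_k}|g|$ is bounded below by a positive constant. By Step~2, this contradicts \eqref{contra}.
\end{proof}

\subsection{Proof of the observation estimate on one interval}\label{sub-proof}

\begin{proof}[Proof of Theorem~\ref{thm-one}]
\step1{We choose the first cell.}
Let $S=|\partial\Omega|$ and $\alpha=\mu/(4S)\le1/4$. Remove from $I$ its initial part of length $2\alpha|I|$. The remaining interval $I'$ carries at least $\mu|I|/2$ of the measure of $D$.

For the moment let $\eps$ be arbitrary, and let $\ell$ be the corresponding chart size. Divide $I'$ into equal intervals of length $\ell^2\sigma_0$, where
\[
 \frac1{2C_4\Lambda}\le\sigma_0\le\frac1{C_4\Lambda}
\]
and $C_4$ is a large constant. Cover $\Kc\cap\partial\Omega$ by at most $C(\Omega)r_0^{1-n}$ balls of radius $r_0=\ell R_0/(2\sqrt M)$ centered on this set. For one such ball $B_{r_0}(x_0)$ and one such interval $J_0$,
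\[
 |D\cap(B_{r_0}(x_0)\times J_0)|\ge c(\Omega)\mu r_0^{n-1}|J_0|.
\]
In the chart at $(x_0,\max J_0)$, this part of $D$ projects to a subset $E$ of the cell
\[
 P_0=[-R_0/2,R_0/2]^{n-1}\times[-\sigma_0,0],
\]
and $|E|\ge\mu_1|P_0|$ with $\mu_1=c(\Omega,M)\mu$. The number $\mu_1$ does not depend on $\eps$ or $C_4$. We can therefore fix $\eps=\min\{\eps_0,\eps_1(n,\mu_1/2)\}$.

\step2{We label the first cell.}
For large $C_4$ we have $2\sigma_0\le\eps$, and the chart times $[-3\sigma_0,0]$ correspond to times at least $\min I+\alpha/\Lambda$. Every vertex $z=(x,t)\in\widehat{P_0}$ has $|x|\le1/40$. By Lemma~\ref{lem-mass} at the point $x_0$,
\[
 H(z,\sigma_0)\ge e^{-C\Lambda}e^{-1/(800\sigma_0)}\ge e^{-\kappa/\sigma_0},
\]
provided that $C_4$ is large. By Lemma~\ref{lem-floor}, $P_0$ has the label $\lambda_0=1/\sigma_0\le2C_4\Lambda$. We may assume $\lambda_0>\lambda_*$.

\step3{We reduce the frequency and observe.}
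Proposition~\ref{prop-cover} gives a cell $P$, with label in $[\lambda_*/2,\lambda_*]$, in which $E$ has density at least $\mu_1/2$. By \eqref{cost}, its duration and its vertices satisfy $\sigma\ge e^{-C\Lambda}$ and $H(z,\sigma)\ge e^{-C\Lambda}$. Proposition~\ref{prop-base} then gives $\int_{E\cap P}|\partial_Au|\ge e^{-C\Lambda}$. Returning to the original variables changes this integral by a bounded factor, and the theorem follows.
\end{proof}

\section{Unique continuation and boundary control}

\subsection{Boundary unique continuation}

\begin{proof}[Proof of Theorem~\ref{thm-uc}]
Let $\mathcal Z$ be the set of $(x,t)\in(\partial\Omega\cap\Oc)\times(0,T)$ such that $u(t)\not\equiv0$ and $\partial_Au(x,t)=0$. By Fubini's theorem, it suffices to prove that $|\mathcal Z|=0$. Suppose not.

The set $\overline\Omega\cap\Oc$ is connected, locally connected and locally compact. It is therefore the union of an increasing sequence of compact connected sets $\Kc_j$. The sets
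\[
 \mathcal T_j=\{t\in(0,T):\norm{u(t)}_{L^2(\Omega\cap\Kc_j)}>0\}
\]
are open and increase to $\{t:u(t)\not\equiv0\}$. Hence $D=\mathcal Z\cap(\Kc_j\times I)$ has positive measure for some $j$ and some compact interval $I\subset\mathcal T_j$.

Replace $\Oc$ by a relatively compact neighborhood of $\Kc_j$. After multiplying $u$ by a constant, we have \eqref{hyp} for some finite $\Lambda$, by continuity in time. Theorem~\ref{thm-one} gives $\int_D|\partial_Au|>0$, which contradicts the definition of $\mathcal Z$.
\end{proof}

\subsection{Null controls and the bang--bang property}

For $y_0\in L^2(\Omega)$ and $v\in L^\infty(D)$, consider
\[
 \partial_ty-\dv(A\nabla y+by)+ay=0,\qquad y|_{\partial\Omega}=v\mathbf1_D,\qquad y(0)=y_0.
\]
The final state is defined by transposition:
\begin{equation}\label{transp}
 \langle y(T),\phi(T)\rangle=\langle y_0,\phi(0)\rangle-\int_Dv\,\partial_A\phi.
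\end{equation}
Here $\phi$ runs over the Dirichlet solutions of $-\partial_t\phi-\dv(A\nabla\phi)+b\cdot\nabla\phi+a\phi=0$ with $\phi(T)\in L^2(\Omega)$. The right side is bounded by a multiple of $\norm{\phi(T)}_2$. Indeed, \eqref{rellich} with a field transversal to $\partial\Omega$ gives
\[
 \norm{\partial_A\phi}_{L^2(\partial\Omega)}^2\le C\norm{\nabla\phi}_2\bigl(\norm{\dv(A\nabla\phi)}_2+\norm{\nabla\phi}_2\bigr),
\]
and then \eqref{energy} and H\"older's inequality bound $\partial_A\phi$ in $L^1(\partial\Omega\times(0,T))$. We call $v$ a \emph{null control} if $y(T)=0$.

\begin{corollary}\label{cor-control}
Let $|D|\ge\mu T>0$. Every $y_0\in L^2(\Omega)$ has a null control with
\[
 \norm v_{L^\infty(D)}\le e^{C(T+1/T)}\norm{y_0}_2.
\]
There is a unique null control of least $L^\infty$ norm, and its absolute value is constant almost everywhere on $D$.
\end{corollary}
\begin{proof}
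By Theorem~\ref{thm-main} with time reversed, the functional $\partial_A\phi|_D\mapsto\langle y_0,\phi(0)\rangle$ is well defined, with norm at most $e^{C(T+1/T)}\norm{y_0}_2$ on a subspace of $L^1(D)$. The Hahn--Banach theorem and \eqref{transp} give the required control. A null control $v$ of least norm exists by weak-$*$ compactness.

Suppose that $|v|\le\norm v_\infty-\delta$ on a set $D'\subset D$ of positive measure, for some $\delta>0$. The first part of the proof gives a bounded null control $v'$ supported in $D'$. For small $\theta>0$, the null control $(1-\theta)v+\theta v'$ has smaller norm than $v$, a contradiction. Thus $|v|=\norm v_\infty$ almost everywhere on $D$. Applying this to the average of two minimizers shows that they coincide.
\end{proof}

\end{document}
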